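\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Conj}[The]{Conjecture}
\newtheorem{Def}[The]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Vs}{{\rm (V$^\star$)}}
\newcommand{\rf}[4]{\par\smallskip\noindent[#1]\, #2 --- {\it #3} --- #4.}

\begin{document}

\begin{center}
{\Large\bf Fujiki's Class $\Cc$ is Closed under Holomorphic Deformations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\small{\bf Abstract.} We prove that, in a holomorphic family of compact complex manifolds over a connected curve, either all the fibres are bimeromorphic to K\"ahler manifolds or at most countably many are. In particular, Fujiki's class $\Cc$ is closed under deformation limits, as had been conjectured. No fibre is assumed to be K\"ahler or Moishezon. The proof has two parts. We first characterise the class $\Cc$ by lower bounds on Monge-Amp\`ere volumes, with no hypothesis on the Hermitian metrics of the manifold. We then prove a differential inequality that keeps these volumes from collapsing in a family.}

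\section{Introduction}

A compact complex manifold $X$ is said to lie in {\bf Fujiki's class $\Cc$} if it is bimeromorphic to a compact K\"ahler manifold ([Fuj78], [Var89]). This class contains the K\"ahler and the Moishezon manifolds. Demailly and P\u{a}un described it intrinsically.

\begin{The}\label{DP} ([DP04]) A compact Hermitian manifold $(X,\omega)$ lies in $\Cc$ if and only if it carries a {\bf K\"ahler current}, that is, a closed $(1,1)$-current $T$ such that $T\geq\delta\omega$ for some $\delta>0$.
\end{The}

By a {\it family} we mean a proper holomorphic submersion $\pi:\X\to B$ with connected fibres $X_t$. Hironaka [Hir62] found a family of projective manifolds with a non-K\"ahler limit, but this limit lies in $\Cc$. Campana [Cam91] and LeBrun-Poon [LP92] showed that $\Cc$ is not open under deformations. Whether it is closed is a long-standing problem (see [DP04, \S5] and [Pop14]).

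\begin{Conj}\label{Conj} Let $\X\to\Delta$ be a family over a disc. If $X_t\in\Cc$ for all $t\neq0$, then $X_0\in\Cc$.
\end{Conj}

For projective or Moishezon fibres, see [Pop13], [Bar15] and [RT21], where extra hypotheses are made, and [Pop19], [LRWW24] and [Li24], where they are removed. That case rests on divisors and line bundles. For K\"ahler fibres, Li reduced the problem, under an extra assumption on the family, to Boucksom's conjecture that a closed positive current of positive volume forces a manifold into $\Cc$ ([Li24], [Bou02]). Li also settled the case of K\"ahler fibres with $c_1=0$ in [Li26]. Families with a K\"ahler fibre are further studied by Liu and Shen [LS26].

Conjecture \ref{Conj} does not follow formally from its K\"ahler case. The blow-ups that make the fibres K\"ahler exist only locally on the base, and the volumes of their centres are not known beforehand to stay bounded as $t\to0$.

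\subsection{The main theorem}

\begin{The}\label{Main} Let $\X\to B$ be a family over a connected complex manifold. Then either {\bf every fibre} lies in $\Cc$, or the set $\{t\in B\mid X_t\in\Cc\}$ is contained in a countable union of locally closed submanifolds of positive codimension.

In particular, if $B$ is a curve and {\bf uncountably many} fibres lie in $\Cc$, then they all do. Hence Conjecture \ref{Conj} holds.
\end{The}

Both alternatives occur, by the examples just quoted. Manifolds in $\Cc$ satisfy the $\partial\bar\partial$-lemma and are balanced [AB95]. Since the Hodge numbers are upper semicontinuous, we get

\begin{Cor} Every deformation limit of manifolds in $\Cc$ is a {\bf balanced $\partial\bar\partial$-manifold} with the same Hodge numbers as the nearby fibres.
\end{Cor}

\subsection{A volume criterion for the class $\Cc$}

Let $T_{ac}$ denote the absolutely continuous part of a positive $(1,1)$-current $T$.

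\begin{Def} An $n$-dimensional compact Hermitian manifold $(Y,\omega)$ has the {\bf uniform volume property} {\rm (V)} if there is a constant $C$ such that, for every $f\geq0$ with $\int_Yf\omega^n\leq1$, there is a closed positive $(1,1)$-current $T$ with
$$T_{ac}^n\geq f\omega^n\qquad\mbox{and}\qquad\int_YT\wedge\omega^{n-1}\leq C.$$
\end{Def}

\begin{The}\label{Crit} A compact complex manifold $X$ lies in $\Cc$ {\bf if and only if} $X\times\Proj^1$ and $X\times X\times\Proj^1$ have property {\rm (V)}.
\end{The}

Necessity follows from Yau's theorem [Yau78]. Our hypothesis is stronger than the one in Boucksom's conjecture, which we do not prove, but it passes to limits.

The usual route from volumes to a K\"ahler current ([Lam99], [DP04], [Chi16], [Pop16], [GL22]) needs a bound on the masses $\int(\omega+dd^c\varphi)^n$. These masses vary with $\varphi$ when $\omega$ is not closed, a difficulty stressed by Dinew and Popovici [DiP20], and they can be unbounded [XZ26]. We bound them only on the set where $\varphi$ has at worst logarithmic poles along a given subvariety. This gives currents that are $\geq N^{-p}\omega$ outside exponentially small sets (\S\ref{S3}). We then regularise them with a loss of positivity of order $e^{-N}$ (\S\ref{S4} and \S\ref{S5}). The regularisation uses the Legendre transform of Kiselman and Demailly ([Kis78], [Dem94]). Its new feature is that it runs over the balls of a {\it singular} metric whose curvature is bounded by a {\it closed} form.

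\subsection{Volumes in a family}

For a Hermitian-symplectic metric on a threefold, Dinew and Popovici [DiP20] showed that the volume plus the squared norm of the $(2,0)$-torsion is a cohomological quantity, the {\it generalised volume}. Similar identities enter \S\ref{S6} twice. They bound the volumes of cycles in a family. In infinitesimal form, they also lead to the inequality $\Delta m\leq Cm$, where $m(t)$ is the least size of a K\"ahler class of volume $1$ on a blow-up of $X_t$. From this inequality we deduce that $m$ is locally bounded, so that Theorem \ref{Crit} applies to the limit fibres.

\section{Preliminaries}

\subsection{Background}

Manifolds are connected, and each compact one carries a fixed Hermitian metric $\omega$ with volume form $dV=\omega^n$. We put $dd^c=(i/\pi)\partial\bar\partial$. Unless otherwise stated, a {\it current} is a closed positive $(1,1)$-current, and its {\it mass} is $\int T\wedge\omega^{n-1}$. A quasi-psh function $\varphi\not\equiv-\infty$ is {\it $\theta$-psh} if $\theta+dd^c\varphi\geq0$. Balls are taken in the charts of a fixed finite atlas. For a proper analytic subset $Z$, we put
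$$\rho_Z:=1+\log^+\big(1/\mbox{dist}(\cdot,Z)\big),\qquad\rho_\emptyset:=1.$$
We use freely the \L{}ojasiewicz inequalities that compare $\mbox{dist}(\cdot,Z)$ with local equations of $Z$.

An irreducible compact complex space lies in $\Cc$ if its desingularisations do. Subvarieties and images of spaces in $\Cc$ lie in $\Cc$, and so do spaces that are projective over them ([Fuj78], [Var89]). A {\bf K\"ahler model} of a manifold $X$ is a composition $\mu:\widetilde X\to X$ of blow-ups with smooth centres such that $\widetilde X$ is K\"ahler. By Hironaka's theorems, every manifold in $\Cc$ has one. We need two more results from [DP04].

\smallskip

(K1)\, On a compact K\"ahler manifold, a nef class $A$ is K\"ahler if $Y\cdot A^{\dim Y}>0$ for every irreducible subvariety $Y$.

(K2)\, In a family of compact K\"ahler manifolds, the K\"ahler cones of the very general fibres are invariant under parallel transport for the $(1,1)$-component of the Gauss-Manin connection.

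\subsection{Toolbox}

The following facts are standard (see [Dem97]).

\smallskip

(I)\, The $\omega$-psh functions $\varphi$ with $\max\varphi=0$ form a compact subset of $L^1$, and $\int e^{-a\varphi}dV\leq C$ for uniform constants $a,C>0$. By Jensen's inequality, their mean values on balls of small radius $r$ are $\geq C\log r$. These statements are locally uniform on the fibres of a family. A set of currents has bounded mass if and only if its Bott-Chern classes are bounded. Its members can then be written $\theta+dd^c\varphi$, with $\max\varphi=0$ and $\theta$ in a bounded subset of a finite-dimensional space of smooth closed forms.

\smallskip

(II)\, The inequality $T_{ac}^n\geq f\omega^n$ is equivalent to the linear inequalities
$$T\wedge\gamma^{n-1}\geq f^{1/n}\,(\gamma^n/\omega^n)^{(n-1)/n}\,\omega^n\qquad\mbox{for all Hermitian metrics }\gamma.$$
Hence it persists when $T$ converges weakly and $f$ converges in $L^1_{loc}$. In particular, it suffices to check (V), with a uniform constant, on a dense set of densities. For bounded potentials, $T_{ac}^n$ is at most the Bedford-Taylor product $T^n$. If $\varphi,v$ are quasi-psh and $v$ is bounded, then $dd^c\max(\varphi,v)=dd^c\varphi$ on $\{\varphi>v\}$ [BT87].

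\smallskip

(III)\, We call a function $\psi(x,s)$ of a point $x$ and a real variable $s$ {\it psh} if $\psi(x,\mbox{Re}\,w)$ is psh in $(x,w)$. By Kiselman's minimum principle [Kis78], its infimum in $s$ over a fixed open interval is psh or $\equiv-\infty$. When $s$ ranges over $\R$, we put
$$\psi_c(x):=\inf_s\,(\psi(x,s)-cs),\qquad I:=\{c\mid\psi_c\not\equiv-\infty\}.$$
Since $\psi_c$ is concave in $c$, the set $I$ is an interval. It contains every slope of every finite convex function $\psi(x,\cdot)$.

\smallskip

(IV)\, For every quasi-psh $\varphi$ on a compact manifold, there are a proper analytic subset $Z$ and a constant $C$ such that $\int e^{-\varphi-C\rho_Z}dV<\infty$. This follows from the coherence of multiplier ideals.

\smallskip

(V$'$)\, If $p:\Proj(F)\to Y$ is the bundle of lines in a vector bundle $F$, then $H^{1,1}_{BC}(\Proj(F),\R)=p^\star H^{1,1}_{BC}(Y,\R)\oplus\R\,c_1(\Oc(1))$.

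\section{The uniform volume property}\label{S3}

\subsection{Passing to modifications and divisors}

We say that $Y$ has {\bf property} \Vs\ if there is a tower $Y_k\to\dots\to Y_0=Y$, with $k\geq0$ and $Y_{i+1}=\Proj(L_i\oplus\Oc)$ for line bundles $L_i$ on $Y_i$, such that $Y_k$ has property (V).

\begin{Lem}\label{her} If $Y$ has property \Vs, so do every smooth modification of $Y$ and every smooth connected divisor $D\subset Y$.
\end{Lem}

\begin{proof} Pulling back the tower, we may assume that $Y$ has property (V). For a modification, we push the given density forward and pull the resulting current back. Its class stays bounded, hence so does its mass.

Let $p:L\to D$ be the normal bundle of $D$. We show that $\Proj(L\oplus\Oc)$ has property (V), by concentrating mass as in [DP04] and taking a tangent current as in [DS18]. Let $\nu$ be a probability measure with continuous, compactly supported density on $L$. Choose a smooth tubular neighbourhood map $\iota$ that induces the identity on $D$ and on $L$, and put $\iota_\varepsilon(v)=\iota(\varepsilon v)$. Property (V) gives currents $\theta_\varepsilon+dd^c\varphi_\varepsilon$, written as in (I), whose volume forms dominate $(\iota_\varepsilon)_\star\nu$. Let $m_\varepsilon$ be the maximum of $\varphi_\varepsilon\circ\iota_\varepsilon$ on $\{|v|\leq1\}$.

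Take a chart $(x,z)$ in which $D=\{z=0\}$, and make $\varphi_\varepsilon$ psh there by adding a fixed smooth function. Its maximum over $\{|x|\leq1,\,|z|\leq r\}$ is convex in $\log r$, at most $C$, and at least $C\log r$ by (I). So its slope is uniformly bounded for small $r$, and
$$\varphi_\varepsilon(x,\varepsilon z)-m_\varepsilon\leq C+C\log^+|z|$$
on any compact set once $\varepsilon$ is small. The constant $C$ is independent of $\nu$.

In the coordinates $(x,z/\varepsilon)$, the transition maps converge in $C^1_{loc}$ to those of $L$, and $\iota_\varepsilon$ converges to the identity. By the choice of $m_\varepsilon$ and the connectedness of $L$, a subsequence of the above functions converges in $L^1_{loc}$ to a $p^\star\theta$-psh function $\Psi\leq C+C\log^+|v|$ on $L$. Here $\theta$ is a limit of the forms $\theta_\varepsilon|_D$. By (II), $(p^\star\theta+dd^c\Psi)_{ac}^n\geq\nu$. By the growth bound, this current extends to $\Proj(L\oplus\Oc)$ in the class $p^\star\{\theta\}+C\,c_1(\Oc(1))$, which is bounded independently of $\nu$.
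\end{proof}

\subsection{A mass bound}

\begin{Prop}\label{mass} Let $Y$ be a compact complex $n$-fold and let $Z\subsetneq Y$ be an analytic subset whose components lie in $\Cc$. There is a constant $C$ such that, for all $N\geq1$ and all $\omega$-psh $\varphi\leq0$,
$$\int_{\{\varphi\geq-N\rho_Z\}}(\omega+dd^c\varphi)_{ac}^{n-1}\wedge\omega\leq CN^{n-1}.$$
\end{Prop}

\begin{proof} We prove that, for every $A>0$,
\begin{equation}\label{B}\sup\bigg\{\int_{\{\varphi\geq-A\rho_Z\}}(A\omega+dd^c\varphi)^n_{ac}\ \bigg|\ \varphi\leq0\mbox{ is $A\omega$-psh}\bigg\}<\infty.\end{equation}
The proposition follows by applying this with $A=2$ to $\varphi/N$.

{\it Case 1: $Z$ is empty or is a smooth K\"ahler divisor $\{s=0\}$.} Choose a Hermitian metric $\kappa\geq A\omega$ on $Y$ whose restriction to $Z$ is closed and for which $A\log|s|$ is $\kappa$-psh. Choose $C$ with $A\log|s|-C<-A\rho_Z$. By (II), it suffices to bound $\int(\kappa+dd^cu)^n$ for $u=\max(\varphi,\,A\log|s|-C,\,-M)$, independently of $M$. By decreasing regularisation [BK07], we may take $u$ smooth and $\kappa$-psh, with $A\log|s|-C\leq u\leq1$. Put $\kappa_u=\kappa+dd^cu$. By Stokes's theorem,
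$$\int\kappa_u^n-\int\kappa^n=\sum_{j=0}^{n-1}\int u\,dd^c(\kappa_u^j\wedge\kappa^{n-1-j}).$$
After expansion, each term contains a factor $dd^c\kappa$ or $d\kappa\wedge d^c\kappa$.

Cover the shell $\{e^{-m-1}\leq|s|\leq e^{-m}\}$ by a bounded number of polydiscs of fixed size in the coordinates $(x,\log z)$, where $Z=\{z=0\}$. In these coordinates $\kappa$ is bounded and $|u|\leq Cm$. The forms $d\kappa$, $d^c\kappa$ and $dd^c\kappa$ are $O(e^{-m})$, because they restrict to zero on $Z$. By the Chern-Levine-Nirenberg inequalities, the shell contributes $O(m^ne^{-m})$, and the complement of a neighbourhood of $Z$ contributes $O(1)$. Summing over $m$ gives (\ref{B}).

{\it Case 2: general $Z$.} We use induction on $\dim Z$. Since $\rho_{Z_1\cup Z_2}=\max(\rho_{Z_1},\rho_{Z_2})$, we may assume $Z$ irreducible. Blow up $Y$ along centres lying over a proper analytic subset $Z_1\subset Z$ until the strict transform of $Z$ is smooth and K\"ahler. Then blow up this strict transform. We get $\mu:Y'\to Y$ and a smooth K\"ahler divisor $D$ with $\mu^{-1}(Z)\subset D\cup\mu^{-1}(Z_1)$. Hence $\rho_Z\circ\mu\leq C\max(\rho_D,\,\rho_{Z_1}\circ\mu)$. The domain of integration in (\ref{B}) is thus covered by two sets. One is controlled by Case 1 on $Y'$, the other by the induction hypothesis for $Z_1$.
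\end{proof}

\subsection{Positivity outside a small set}

\begin{Prop}\label{weak} Let $Y$ have property \Vs\ and let $Z\subsetneq Y$ be an analytic subset whose components lie in $\Cc$. There is $p>0$ such that, for every $N\geq2$, there are a current $T$ of mass $\leq1$ and a Borel set $E$ with
$$T\geq N^{-p}\,{\bf 1}_{Y\setminus E}\,\omega\qquad\mbox{and}\qquad\int_Ee^{N\rho_Z}dV\leq1.$$
\end{Prop}

\begin{proof} Constant factors in these bounds can be absorbed by increasing $p$ and replacing $N$ with a fixed multiple of it. Write $\rho=\rho_Z$.

{\it Step 1: $Y$ has property {\rm (V)}.} We adapt the duality argument of [Lam99], [Chi16] and [Pop16]. Let ${\cal F}$ be the weakly compact convex set of functions $0\leq f\leq1$ with $\int(1-f)e^{N\rho}dV\leq1$. Put $\delta=cN^{1-n}$, with $c>0$ small. It suffices to find $f\in{\cal F}$ and a current $T\geq\delta f\omega$ of mass $\leq1$, since we can then take $E=\{f<1/2\}$.

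If there is no such pair, the Hahn-Banach theorem gives a smooth semi-positive $(n-1,n-1)$-form $\Omega$ such that
\begin{equation}\label{sep}\int T\wedge\Omega<\delta\int f\,\omega\wedge\Omega\end{equation}
for all $f\in{\cal F}$ and all currents $T$ of mass $\leq1$. Write $\omega\wedge\Omega=g\,dV$. By (\ref{sep}), ${\bf 1}_{\{g=0\}}\notin{\cal F}$. So we can rescale $\Omega$ to make $\nu:=\min(g,e^{N\rho})\,dV$ a probability measure. Then $f={\bf 1}_{\{g\leq e^{N\rho}\}}$ lies in ${\cal F}$, and for this $f$ the right side of (\ref{sep}) is at most $\delta$.

By (V), there is a current $T=\theta+dd^c\varphi$ of mass $\leq C$ with $T_{ac}^n\geq\nu$. By (I) and the bound $\nu\leq e^{N\rho}dV$, the set $G=\{\varphi\geq-C'N\rho\}$ has $\nu(G)\geq1/2$ for a uniform $C'$. The smallest eigenvalue $\lambda$ of $T_{ac}$ satisfies $T_{ac}^n\leq n\lambda\,T_{ac}^{n-1}\wedge\omega$. The Cauchy-Schwarz inequality and Proposition \ref{mass} give
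$$\frac14\leq\int_G\lambda\,d\nu\int_G\lambda^{-1}d\nu\leq CN^{n-1}\int T\wedge\Omega.$$
This contradicts (\ref{sep}) if $c$ is small.

{\it Step 2: descent from $P=\Proj(L\oplus\Oc)$ to $Y$.} The components of the preimage of $Z$ in $P$ lie in $\Cc$. By induction on the height of the tower, and by averaging over the circle action, we get an invariant current $T\geq\delta f\omega_P$ of bounded mass. Here $\delta=N^{-p}$, $0\leq f\leq1$ and $\int_P(1-f)e^{N\rho}dV\leq C$.

Away from the zero and infinity sections, $T$ has local potentials $\psi(x,s)$, where $s=\log|z|$ and $z$ is a fibre coordinate. By (V$'$), their slopes in $s$ are uniformly bounded. Changing the potential or the trivialisation changes $\psi_c$ by a pluriharmonic function. So the forms $dd^c\psi_c$, for $c\in I$, are global currents on $Y$ with bounded classes, and $T':=\int_Idd^c\psi_c\,dc$ has bounded mass.

We estimate $T'$ in a chart. Replace $f$ by $0$ for $s\notin[0,1]$. Let $\psi^\eta\downarrow\psi$ be obtained by convolution followed by the addition of $\eta\sqrt{1+s^2}$. Its complex Hessian is at least $\delta'f^\eta$ times the identity, where $f^\eta$ is the convolution of $f$ and $\delta'$ is a fixed multiple of $\delta$. For $c$ interior to $I$, the infimum defining $\psi^\eta_c$ is attained at a unique point $s(x,c)$. The Hessian of $\psi_c^\eta$ is a Schur complement of that of $\psi^\eta$ at this point, so it is at least $\delta'f^\eta$. Moreover $dc=\partial_s^2\psi^\eta\,ds\geq\delta'f^\eta ds$. For a compact interval $J$ interior to $I$, we get
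$$\int_Jdd^c\psi_c^\eta\,dc\geq c'\delta^2\bigg(\int_0^1(f^\eta)^2\,{\bf 1}_J(\partial_s\psi^\eta)\,ds\bigg)\omega.$$
As $\eta\to0$, we have $\psi_c^\eta\downarrow\psi_c$, while $f^\eta\to f$ and $\partial_s\psi^\eta\to\partial_s\psi$ almost everywhere. The slope $\partial_s\psi$ lies in $I$. It is interior to $I$ almost everywhere on $\{f>0\}$, since $f$ vanishes almost everywhere on the intervals where $\psi(x,\cdot)$ is affine. Letting $J$ exhaust the interior of $I$, we get $T'\geq c'\delta^2(\int_0^1f^2ds)\,\omega$. Where the bracket is less than $1/4$, we have $\int_0^1(1-f)\,ds\geq1/2$. So $e^{N\rho}$ has bounded integral over that set.
\end{proof}

\section{Tools for the regularisation}\label{S4}

In this section, $X$ is a compact complex $n$-fold.

\subsection{A singular metric on the cotangent bundle}

Let $\gamma$ be a smooth closed real $(1,1)$-form. A {\bf $\gamma$-negative metric} on a holomorphic vector bundle is a family $h$ of Hermitian seminorms on the fibres, definite almost everywhere, such that $\log|\xi|_h$ is $\gamma$-psh for every non-zero local holomorphic section $\xi$. Suppose $\gamma=dd^ca$ on a ball. Convolving $e^{2a}h$ in a holomorphic frame and multiplying by $e^{\eta|x|^2}$ gives smooth metrics of strictly negative Griffiths curvature that decrease to $e^{2a}h$. It follows that tensor products and exterior powers of such metrics are again of this kind.

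\begin{Lem}\label{tame} If $P=\Proj(TX\oplus\Oc)$ has property \Vs, there are a smooth closed form $\gamma$, a $\gamma$-psh function $\psi$ and a $\gamma$-negative metric on $T^\star X$.
\end{Lem}

\begin{proof} Call a torsion-free coherent sheaf {\it tame} if, outside an analytic set of codimension $\geq2$, it is locally free and has a $\gamma$-negative metric for some smooth closed $\gamma$ on $X$. Line bundles are tame. Tameness passes to subsheaves, tensor products and exterior powers. It therefore passes to duals, because ${\cal E}^\star=\Lambda^{r-1}{\cal E}\otimes(\det{\cal E})^{-1}$ in codimension $1$ when ${\cal E}$ has rank $r$.

By Proposition \ref{weak} with $Z=\emptyset$, there is a current $T$ on $P$ with $T_{ac}>0$ on a set of positive measure. Let $p:P\to X$ be the projection. By (V$'$), we may rescale $T$ so that its class is $p^\star\{\theta\}+c_1(\Oc(1))$. With ${\cal I}(mT)$ denoting the multiplier ideal, put
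$${\cal S}=p_\star\big(K_{P/X}\otimes\Oc(m)\otimes{\cal I}(mT)\big),\qquad{\cal Q}=p_\star\big(K_{P/X}\otimes\Oc(m-1)\otimes{\cal I}(mT)\big).$$

We claim that ${\cal Q}\neq0$ for large $m$. Choose $x$ at which base change holds for all these sheaves and for which $T|_{P_x}$ has positive absolutely continuous volume. By the Ohsawa-Takegoshi theorem, the fibre of ${\cal Q}$ at $x$ contains $H^0(\Proj^n,\,\Oc(m-n-2)\otimes{\cal I}(mT|_{P_x}))$. By [DX24, Theorem 1.1], the dimension of this space, multiplied by $n!/m^n$, has a limit that is at least the non-pluripolar volume of $T|_{P_x}$. That volume is positive by (II), which proves the claim.

Over a ball in $X$, a potential of $\theta$ makes $T$ the curvature of a singular metric on $\Oc(1)$. For a projective morphism and a semi-positively curved singular line bundle, the $L^2$ metric on the direct image of the relative adjoint bundle, twisted by the multiplier ideal, is semi-positively curved. This theorem of Berndtsson, P\u{a}un and Takayama is stated in this form in [HPS18, Theorem 21.1]. Changing the potential only rescales the $L^2$ metric. Hence the dual metrics define a negative metric on ${\cal S}^\star$ for a multiple of $\theta$, and ${\cal S}$ is tame.

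Multiplication by $p_\star\Oc(1)=T^\star X\oplus\Oc$ gives injections ${\cal Q}\to{\cal S}$ and $T^\star X\oplus\Oc\to{\cal H}om({\cal Q},{\cal S})$. So $T^\star X\oplus\Oc$ is tame. Its metric $h$ extends to $X$, because psh functions extend across analytic sets of codimension $\geq2$. We restrict $h$ to $T^\star X$ and put $\psi=\log|(0,1)|_h$.
\end{proof}

\subsection{Maximal functions}

Let $h$ be a $\gamma$-negative metric on $T^\star X$, scaled so that $|\xi|_h\leq|\xi|_\omega$. The function $\psi_0=\frac12\log\det_\omega h$ is quasi-psh and $|\xi|_h\geq e^{\psi_0}|\xi|_\omega$. Put
$$K_x:=\{v\in T_xX\mid|\xi(v)|\leq|\xi|_h\mbox{ for all }\xi\}.$$
Let $R_s(x)$ be the set of endpoints of the Lipschitz paths $y:[0,e^s]\to X$ with $y(0)=x$ and $\dot y\in K_y$ almost everywhere. These sets increase with $s$, and $R_s(x)\subset B(x,Ce^s)$.

If $h$ is smooth, $R_s(x)$ is the closed ball of radius $e^s$ for the dual metric. If smooth metrics $h^\eta$ decrease to $h$ in a chart, their small balls decrease to $R_s(x)$, by Ascoli's theorem. For an upper semicontinuous function $u$, we put
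$$u_s(x):=\max_{R_s(x)}u.$$

\begin{Lem}\label{max} (i)\, If $\gamma=0$ and $u$ is psh in a chart, then $u_s(x)$ is psh in $(x,s)$ for $x$ in a relatively compact subset and $s\ll0$.

(ii)\, There are a proper analytic subset $Z\subset X$ and a constant $C_0$ such that
\begin{equation}\label{ball}B\big(x,\,e^{2s-C_0\rho_Z(x)}\big)\subset R_s(x)\qquad\mbox{for all }x\notin Z\mbox{ and }s\leq0.\end{equation}
\end{Lem}

\begin{proof} (i)\, By decreasing approximation, we may assume that $u$ and $h$ are smooth and that the dual metric has strictly positive Griffiths curvature. Using a normal frame, we see that every $v_0\in K_{x_0}$ extends to a holomorphic vector field with $v(x)\in K_x$ near $x_0$. For a continuous psh function $F(x,\zeta)$, put
$$(M_kF)(x,\zeta):=\max_{v\in K_x}F(x+\zeta v/k,\,\zeta).$$
At each point, $M_kF$ is touched from below by a psh function $F(x+\zeta v(x)/k,\zeta)$. So $M_kF$ is psh. As $k\to\infty$, the iterates $M_k^ku$ converge locally uniformly to $u_{\log|\zeta|}(x)$, by the convergence of Euler polygons. This proves (i).

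(ii)\, Take $Z$ from (IV) applied to $4n\psi_0$. The $h^\eta$-distance to $x$ has gradient at most $Ce^{-\psi_0}$. On a ball $B(x,2r)$ with $r$ small compared to $e^{-\rho_Z(x)}$, this gradient has $L^{4n}$ norm at most $e^{C\rho_Z(x)}$. By Morrey's inequality in real dimension $2n$, the distance is at most $r^{1/2}e^{C\rho_Z(x)}$ on $B(x,r)$, uniformly in $\eta$. This gives (\ref{ball}).
\end{proof}

We take $C_0$ so large that, for any analytic set $Z'$, the function $\rho_{Z'}$ varies by at most $1$ on $B(x,e^{-C_0\rho_{Z'}(x)})$.

\subsection{Two potentials with different poles}

\begin{Lem}\label{pair} Suppose that $X\times\Proj^1$ has property \Vs, and let $Z\subsetneq X$ be an analytic subset whose components lie in $\Cc$. For all $A,K>0$, there are a smooth closed form $\beta$, $\beta$-psh functions $\varphi_2\leq\varphi_1\leq0$ and a set $E$ such that
$$\varphi_2\leq\varphi_1-A\rho_Z\quad\mbox{outside }E\qquad\mbox{and}\qquad\int_Ee^{K\rho_Z}dV<\infty.$$
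\end{Lem}

\begin{proof} We may assume $Z\neq\emptyset$. Let $|g|^2\leq1$ be patched from sums of squares of local generators of the ideal of $Z$, and let $\zeta$ be the coordinate on $\C\subset\Proj^1$. Let $Y\to X\times\Proj^1$ be a sequence of blow-ups over $Z\times\{0\}$ that principalises the ideal of this set. Locally over $X$, the map $[\zeta:g]$ is holomorphic on $Y$. Hence $\omega_Y$ has density at least $c|g(x)|^{-2}$ on the disc $D_x=\{x\}\times\{|\zeta|<|g(x)|\}$.

The preimage of $Z$ in $Y$ is projective over $Z$, so its components lie in $\Cc$. Apply Lemma \ref{her} and Proposition \ref{weak} to this preimage, with $N$ large, and push the current down to $X\times\Proj^1$. Let $E$ be the set of $x$ for which the exceptional set fills more than half of $D_x$. By Fubini's theorem, $\int_Ee^{K\rho_Z}dV<\infty$ if $N$ is large enough. For almost every $x\notin E$, the slice of the current has mass at least some fixed $2\delta>0$ on $D_x$.

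By (V$'$), the current is $\beta+dd^cG$ on $X\times\C$, with $\beta$ a closed form on $X$. Let $G(x,s)$ be the mean of $G$ on $\{|\zeta|=e^s\}$. Define $I$ as in (III) and put $c=\inf I+\delta$. For almost every $x\notin E$, the slope of $G(x,\cdot)$ is at least $c+\delta$ for $s\geq\log|g(x)|$. So $c\in I$, and the $\beta$-psh functions $\varphi_1=G(\cdot,0)$ and $\varphi_2=G_c$ satisfy $\varphi_2\leq\varphi_1$ everywhere and $\varphi_2\leq\varphi_1+\delta\log|g|$ at these $x$. It remains to subtract constants and to multiply $\beta,\varphi_1,\varphi_2$ by $A/\delta$.
\end{proof}

\section{Proof of the volume criterion}\label{S5}

We prove by induction on $n=\dim X$ that $X\in\Cc$ whenever $X\times\Proj^1$ and $X\times X\times\Proj^1$ have property \Vs. This implies Theorem \ref{Crit}. The case $n=1$ is trivial.

Every irreducible subvariety of $X$ other than $X$ is the image of a smooth divisor $D$ in a modification of $X$. By Lemma \ref{her}, $D\times\Proj^1$ and $D\times D\times\Proj^1$ have property \Vs. By induction, {\it all the proper subvarieties of $X$ lie in $\Cc$}. Lemma \ref{her} also gives \Vs\ for $X$ and for $\Proj(TX\oplus\Oc)$. The latter is the exceptional divisor of the blow-up of $X\times X\times\Proj^1$ along the diagonal times $\{0\}$.

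Take $\gamma$, $\psi\leq0$ and $h$ from Lemma \ref{tame}, then $Z$ and $C_0$ from Lemma \ref{max}, and put $\rho=\rho_Z$. By (I), the mean of $\psi$ on a ball of small radius $r$ is at least $C_1\log r$ for some $C_1$. Take $\beta,\varphi_1,\varphi_2,E$ from Lemma \ref{pair} with
$$A=2C_0C_1,\qquad K=2n(4+C_0)+1.$$
By (IV), there is a proper analytic subset $Z'\supset Z$ with $\int e^{-32n\varphi_2-C\rho'}dV<\infty$, where $\rho'=\rho_{Z'}$. All these data are now fixed. Below, $N$ is a large integer and {\it all constants are independent of $N$}.

\medskip

{\it Step 1: there is $0\leq L\leq CN$ such that}
\begin{equation}\label{L}\varphi_2\leq L-2N+(\psi+\varphi_1)_{-2N}\qquad\mbox{on }X.\end{equation}

For $y\notin Z$, the ball $B$ of centre $y$ and radius $e^{-4N-C_0\rho(y)}$ lies in $R_{-2N}(y)$. Denote means over $B$ by brackets. We have $\varphi_2(y)\leq\langle\varphi_2\rangle+C$ and $\langle\psi\rangle\geq-4C_1N-C_0C_1\rho(y)$. If $\rho(y)\leq N$, then (\ref{L}) follows from $\varphi_2\leq\varphi_1$. If $\rho(y)\geq N$, then $E$ fills less than half of $B$, by the choice of $K$. Hence
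$$\varphi_2(y)\leq\langle\varphi_1\rangle-C_0C_1\rho(y)+C,$$
and (\ref{L}) follows again. The last inequality also shows that $\varphi_2=-\infty$ on $Z$.

\medskip

{\it Step 2: the current to be regularised.} Apply Proposition \ref{weak} to $X$ and $Z'$ with exponent $N^3$, and multiply the current by a small fixed constant. By (I), we get a bounded closed form $\theta$, a function $u\leq0$ and a set $E'$ with
$$\theta+dd^cu\geq N^{-q}\,{\bf 1}_{X\setminus E'}\,\omega,\qquad\int_{E'}e^{N^3\rho'}dV\leq1,\qquad\int_Xe^{-32nu}dV\leq C,$$
for some fixed $q$. For $x\notin Z'$ and $s\leq0$, the set $R_s(x)$ contains a ball centred at $x$ of volume at least $e^{4ns-C\rho'(x)}$, on which $\rho'$ varies by at most $1$. The integral bounds on $\varphi_2$ and $u$ give
\begin{equation}\label{low}(\varphi_2)_s(x)+u_s(x)\geq s/4-C\rho'(x).\end{equation}

\medskip

{\it Step 3: the Legendre transform.} Put
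$$W(x,s):=\max\big\{s+L+(\psi+\varphi_1)_s(x),\ (\varphi_2)_s(x)\big\}+u_s(x)-s/2,\qquad w(x):=\inf_{s\leq0}W(x,s).$$
Concatenating paths in (\ref{L}) gives $(\varphi_2)_{-2N}\leq L-2N+(\psi+\varphi_1)_{-2N+1}$. Hence $W(x,s)\geq W(x,-2N)$ for $s\geq-2N+1$. On the other hand, $W(x,-2N)\leq CN$, while $W(x,s)\geq-s/4-C\rho'(x)$ by (\ref{low}). So, for $x\notin Z'$, the number $w(x)$ is finite and is the infimum of $W(x,s)$ over a range
\begin{equation}\label{range}-C_2N\rho'(x)\leq s\leq-2N+1.\end{equation}

\medskip

{\it Step 4: $w$ is locally very close to a strictly psh function.} Fix coordinate balls $B_j'\Subset B_j\Subset B_j''$ such that the $B_j'$ cover $X$. On $B_j''$, let $a,b,c$ be potentials of $\gamma,\beta,\theta$ with bounded $C^1$ norms. Let $g_k$ be finitely many generators of the ideal of $Z'$, scaled so that $e^{-C\rho'}\leq\max_k|g_k|\leq e^{-\rho'}$. Let $\tilde u(y)$ be the mean of $u+c$ on the ball of centre $y$ and radius $r(y)=\max_k|g_k(y)|^{N^2}$.

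Means of psh functions increase with the radius. So $\tilde u$ is the maximum over $k$ of the means of $(u+c)(y+g_k(y)^{N^2}v)$ over $|v|\leq1$, and it is psh. Near a point outside $Z'$, only the indices with $|g_k|\geq\frac12\max_l|g_l|$ matter. For these, the maps $y\mapsto y+g_k(y)^{N^2}v$ are $C^1$-close to the identity. Their values lie in $E'$ for less than half of the $v$, because the balls have volume at least $e^{-CN^2\rho'(y)}$. Therefore
$$\tilde u-\delta|y|^2\quad\mbox{is psh},\qquad\mbox{where }\delta:=c_0N^{-q}\mbox{ and }c_0>0\mbox{ is fixed}.$$

The metric $e^{2a}h$ is $0$-negative. Mark its balls and maximal functions with a superscript $j$. By Lemma \ref{max} and (III), the functions
\begin{align*}W^j(x,\tau)&:=\max\big\{\tau+L+(\psi+a+\varphi_1+b)^j_\tau,\ (\varphi_2+b)^j_\tau\big\}+(\tilde u-\delta|y|^2)^j_\tau-\tau/2,\\ w^j(x)&:=\inf_{\tau<-N}W^j(x,\tau)\end{align*}
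are psh for $x\in B_j$ and $\tau<-N$. We claim that
\begin{equation}\label{close}\big|w^j+\delta|x|^2-(a/2+b+c)-w\big|\leq Ce^{-N}\qquad\mbox{on }B_j\setminus Z'.\end{equation}

Put $s=\tau+a(x)$, $\varepsilon=C'e^{-N}$ with $C'$ large, and $P=a/2+b+c-\delta|x|^2$. The balls involved have diameter $O(e^{-N})$. So $a,b,c$ and $|y|^2$ vary by $O(e^{-N})$ on them, and $R_{s-\varepsilon}(x)\subset R^j_\tau(x)\subset R_{s+\varepsilon}(x)$. Since $\tilde u\geq u+c$, we get
$$W^j(x,\tau)\geq W(x,s-\varepsilon)+P(x)-C\varepsilon.$$

Now suppose that $s+2\varepsilon$ lies in the range (\ref{range}), and let $y\in R_{s+\varepsilon}(x)\setminus Z'$. We have $\mbox{dist}(y,Z')\leq\mbox{dist}(x,Z')+Ce^s$. Hence $\min(\rho'(x),|s|)\leq C\rho'(y)$, and therefore $|s|\leq CN\rho'(y)$. For large $N$,
$$r(y)\leq e^{-N^2\rho'(y)}\leq e^{2(s-N)-C_0\rho(y)}.$$
By (\ref{ball}), $B(y,r(y))\subset R_{s-N}(y)\subset R_{s+2\varepsilon}(x)$. For $y\in Z'$ we have $r(y)=0$. In both cases $\tilde u(y)\leq u_{s+2\varepsilon}(x)+c(x)+C\varepsilon$. Thus
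$$W^j(x,\tau)\leq W(x,s+2\varepsilon)+P(x)+C\varepsilon.$$
Taking infima and using Step 3 proves (\ref{close}).

\medskip

{\it Step 5: gluing.} Put $\Gamma=\gamma/2+\beta+\theta$ and $v_j=w^j-P$ on $B_j$. Then $\Gamma+dd^cv_j\geq c_1N^{-q}\omega$ for a fixed $c_1>0$. By (\ref{close}), $v_j\leq v_l+C_3e^{-N}$ almost everywhere on $B_j\cap B_l$, hence everywhere. Choose fixed cut-off functions $\chi_j\geq0$, supported in $B_j$ and equal to $1$ on $B_j'$, and put
$$v(x):=\max_{j\,:\,x\in B_j}\big(v_j(x)+C_3e^{-N}\chi_j(x)\big).$$
Near $\partial B_j$, the $j$-th term is dominated by another term. So $v$ is quasi-psh and
$$\Gamma+dd^cv\geq(c_1N^{-q}-Ce^{-N})\,\omega.$$
For large $N$ this is a K\"ahler current, and $X\in\Cc$ by Theorem \ref{DP}. \hfill$\Box$

\begin{Cor}\label{limit} Let $t_j\to t$ in the base of a family of $n$-folds. Let $A_j$ be K\"ahler classes on K\"ahler models $\mu_j:\widetilde X_j\to X_{t_j}$, with $A_j^n\geq1/2$. If the Bott-Chern classes $\mu_{j\star}A_j$ have uniformly bounded smooth representatives, then $X_t\in\Cc$.
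\end{Cor}

\begin{proof} Extend a given continuous probability density on $X_t\times X_t\times\Proj^1$ to the nearby fibres. By Yau's theorem, the product class on $\widetilde X_j\times\widetilde X_j\times\Proj^1$ contains a K\"ahler form whose volume form dominates a fixed multiple of the pulled-back density. By (I), the direct images of these forms have uniformly bounded masses. By (II), any weak limit, multiplied by a fixed constant, is as required in (V). The same argument applies to $X_t\times\Proj^1$.
\end{proof}

\section{Families of manifolds in the class $\Cc$}\label{S6}

\subsection{K\"ahler models and parallel transport}

\begin{Lem}\label{gen} For every family $\X\to B$, there is a set $\Sigma\subset B$, contained in a countable union of locally closed submanifolds of positive codimension, with the following property. Let $t\notin\Sigma$, let $\widetilde X\to X_t$ be a composition of blow-ups with smooth centres, and let $Y\subset\widetilde X$ be a subvariety. Then the centres and $Y$ extend together to flat families over a neighbourhood of $t$.
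\end{Lem}

\begin{proof} Relative Douady spaces have countably many components [Fuj79]. We apply this to each centre in turn, then to $Y$, and we stratify. All such data are then parametrised by countably many complex manifolds mapping to $B$. Let $\Sigma$ be the set of critical values of these maps.
\end{proof}

Let $U_0$ be the open set of points near which $\X$ can be blown up, along centres smooth over the base, to a family $\X'$ of K\"ahler manifolds. By the Kodaira-Spencer stability theorem,
\begin{equation}\label{open}t\notin\Sigma\ \mbox{ and }\ X_t\in\Cc\quad\Longrightarrow\quad t\in U_0.\end{equation}
So Theorem \ref{Main} asserts that all the fibres lie in $\Cc$ once those over some open set do. A coordinate ball is covered by the discs through any one of its points. Hence it suffices to treat the case where {\it $B=\Delta$ is a disc and $U_0\neq\emptyset$}. We may assume $n\geq2$.

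Let $U$ be a component of $U_0$. Cover it by countably many small discs carrying families $\X'$ as above, and add their sets $\Sigma$ to $\Sigma$, which stays countable. We identify the cohomology of every fibre with that of $\X$ and put $H=H^2(\X,\R)$. Over $U$, the space $H_\C$ has a Hodge decomposition, with holomorphic Hodge filtration $F^2_t\subset F^1_t$. {\it Parallel transport} refers to the connection on $H^{1,1}_t$ obtained by projecting the flat one.

To a K\"ahler class $A$ on a K\"ahler model $\mu:\widetilde X\to X_t$, we attach
$$\alpha=\mu_\star A\qquad\mbox{and}\qquad e=(e_2,\dots,e_n),\quad e_j=\mu_\star\big((A-\mu^\star\alpha)^j\big)\in H^{2j}(\X,\R).$$
The class $A-\mu^\star\alpha$ is a combination of exceptional divisors. By the projection formula,
\begin{equation}\label{proj}\mu_\star(A^k)=\alpha^k+\sum_{j=2}^k{k\choose j}\alpha^{k-j}e_j.\end{equation}
In particular, $A^n$ is a fixed polynomial $\Pi(\alpha,e)$. Let $\K$ be the closure over $U$ of the set of these triples $(t,\alpha,e)$ with $t\in U\setminus\Sigma$. Let $\K_t$ be its fibre over $t$.

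\begin{Lem}\label{par} Parallel transport of $\alpha$ along any path in $U$, with $e$ fixed, preserves $\K$ and the value of $\Pi$.
\end{Lem}

\begin{proof} It suffices to treat a path in one of the small discs $V$, and a triple that comes from a K\"ahler class $A$ over a point $t\notin\Sigma$. Pulling $A$ back to a higher model does not change $(\alpha,e)$, and the pull-back is a limit of K\"ahler classes. So we may assume that the model is a sequence of blow-ups of $X_t'$. By Lemma \ref{gen}, it extends near $t$. We first extend it along the whole path.

As $V$ is small, $\X'$ carries a closed real $2$-form $\widetilde\omega$ whose $(1,1)$-part is positive on the fibres. For a $p$-cycle $Y$ in a fibre, the generalised volume $\int_Y\widetilde\omega^p$ is locally constant in $Y$ and is at least $\int_Y(\widetilde\omega^{1,1})^p$. By Bishop's compactness theorem, the components of the relative cycle space are proper over the base (cf. [Fuj78] and [DP04, \S5]).

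Replace the base by an irreducible component that contains the local family of first centres, and blow up the support of the universal cycle. After shrinking $V$ slightly, the new family has a form of the same kind: add to $\widetilde\omega$ a small multiple of the curvature of a relatively ample line bundle. We can therefore repeat the construction for each centre. We end up with an irreducible space $S$, proper and surjective over $V$. Over a Zariski open subset $S^\circ$, we have a family of K\"ahler models that includes the given one.

Desingularise $S$. The map $S\to V$ is then a proper submersion outside a discrete subset of $V$. So the given path is a $C^1$ limit of projections of paths in $S^\circ$ that start near the given model and have very general endpoints. By (K2), $A$ is carried along these paths to K\"ahler classes. The exceptional divisors have flat classes of type $(1,1)$, so $\alpha$ is transported in parallel and $e$ is constant. The derivative of $A$ has type $(2,0)+(0,2)$, so $A^n$ is constant. We conclude by passing to the limit.
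\end{proof}

\subsection{A linear form that controls masses}

Fix a point of $\overline U$, take it as the origin, and shrink $\Delta$ around it as often as needed. Put $U^\star=(U\cap\Delta)\setminus\{0\}$. We may assume that the direct images of $\Oc$ and $\Omega^2_{\X/\Delta}$ commute with base change away from $0$, and that
$$R^2\pi_\star\Oc\simeq\Oc^r\oplus\bigoplus_{j=1}^l\Oc/(t^{k_j}).$$
Let $\Lambda:H_\C\otimes\Oc\to R^2\pi_\star\Oc$ be the natural map. For $\alpha\in H_\C$, write $\Lambda(\alpha)=(a_t(\alpha),\,c_t(\alpha))$, where $c_{j,t}(\alpha)$ is a polynomial in $t$ of degree $<k_j$. Put
$$\zeta_t(\alpha):=\big(t^{-k_j}c_{j,t}(\alpha)\big)_j\in\C^l.$$
For $t\in U^\star$, we have $F^1_t=\ker a_t$.

Represent the free and the torsion generators by $\bar\partial$-closed $(0,2)$-forms $G_i$ and $G_j'$ on $\X$, and choose $(0,1)$-forms $\eta_j$ with $\bar\partial\eta_j=t^{k_j}G_j'$. Choose closed real representatives $\tilde\alpha$ and $(0,1)$-forms $\eta(\alpha)$, both linear in $\alpha\in H$, such that
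$$\tilde\alpha^{0,2}=\sum_ia_{i,t}(\alpha)\,G_i+\sum_jc_{j,t}(\alpha)\,G'_j+\bar\partial\eta(\alpha).$$
Fix a Gauduchon metric $\omega_0$ on $X_0$. For $(\alpha,z)\in H\oplus\C^l$, put
$$\Theta(\alpha,z):=\tilde\alpha-2\,\mbox{Re}\ d\Big(\eta(\alpha)+\sum_jz_j\eta_j\Big),\qquad\ell(\alpha,z):=\int_{X_0}\Theta(\alpha,z)\wedge\omega_0^{n-1},$$
and let $\ell_t(\alpha):=\ell(\alpha,\zeta_t(\alpha))$. If $t\in U^\star$ and $\alpha$ has type $(1,1)$ on $X_t$, then $\Theta(\alpha,\zeta_t(\alpha))$ restricts to a $(1,1)$-form on $X_t$ that represents $\alpha$.

\begin{Lem}\label{lin} For $t\in U^\star$ close to $0$ and $\alpha$ pseudo-effective on $X_t$, we have
$$|\alpha|+|\zeta_t(\alpha)|\leq C\,\ell_t(\alpha).$$
Hence $\alpha$ has a smooth representative bounded by $C\ell_t(\alpha)$, and its currents have mass at most $C\ell_t(\alpha)$.
\end{Lem}

\begin{proof} Otherwise, normalising and letting $t\to0$, we get a unit vector $(\alpha,z)$ with $\ell(\alpha,z)\leq0$. By the $\partial\bar\partial$-lemma on the $X_t$ and by (I), the restriction of $\Theta(\alpha,z)$ to $X_0$ is a $(1,1)$-form with a pseudo-effective Bott-Chern class. Its Gauduchon degree is $\leq0$, so it equals $dd^cf$ for a smooth $f$. In particular $\alpha=0$.

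Put $\eta=\sum z_j\eta_j$. The real form $\eta+\bar\eta+d^cf$ is closed on $X_0$, and its class extends to $\X$. So the class of $\eta$ in $H^1(X_0,\Oc)$ lifts to $H^1(\X,\Oc)$. It is therefore killed by the connecting map of $0\to\Oc\stackrel{t}{\to}\Oc\to\Oc_{X_0}\to0$. But its image under that map is the class of $\sum z_jt^{k_j-1}G_j'$. Hence $z=0$, a contradiction.
\end{proof}

Let $\sigma_1,\dots,\sigma_r$ be a basis of the free sheaf $\pi_\star\Omega^2_{\X/\Delta}$. These forms are linearly independent on every fibre, including $X_0$. They are closed on the fibres over $U$, hence on all fibres. For $\sigma=\sum x_i\sigma_i(t)$, put $\|\sigma\|=|x|$. The cohomology class of $\sigma$, also denoted $\sigma$, satisfies $|\sigma|\leq C\|\sigma\|$. Primes will denote derivatives in $t$.

\begin{Lem}\label{two} Let $t\in U^\star$ be close to $0$ and let $\sigma\in F^2_t$.

(i)\, We have $a_t'(\sigma)=0$ and $|\zeta_t'(\sigma)|\leq C\|\sigma\|$.

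(ii)\, For every K\"ahler class $A$ on a K\"ahler model $\mu$ of $X_t$,
$$A^{n-2}\cdot\mu^\star(\sigma\bar\sigma)\geq c\,A^n\,\|\sigma\|^2/\ell_t(\mu_\star A)^2.$$
The constants $c,C>0$ are independent of $t$, of the model and of $A$.
\end{Lem}

\begin{proof} (i)\, The map $\Lambda$ is induced by $\Omega^\bullet_{\X/\Delta}\to\Oc$. The Gauss-Manin connection sends the image of $\R^2\pi_\star\Omega^{\geq2}_{\X/\Delta}$ into that of $\R^2\pi_\star\Omega^{\geq1}_{\X/\Delta}$. This form of Griffiths transversality holds for every family [KO68]. Thus $\Lambda(\sigma_i)=\Lambda(\sigma_i')=0$ on all of $\Delta$. In other words, $a_t(\sigma_i)=a_t(\sigma_i')=0$, and both $\zeta_t(\sigma_i)$ and $\zeta_t(\sigma_i')$ are holomorphic at $0$. Now apply the Leibniz rule.

(ii)\, By Yau's theorem, $A$ contains a K\"ahler form $g$ with $g^n\geq c\,A^n\mu^\star\omega^n$. By Lemma \ref{lin}, $\mu_\star g\leq C\ell_t(\mu_\star A)\,\omega$ on a set $G\subset X_t$ of at least half the volume. Integrate $\sigma\wedge\bar\sigma\wedge g^{n-2}=c_n|\sigma|_g^2\,g^n$ over $G$. It remains to note that $\int_G|\sig|^2dV\geq c\|\sigma\|^2$. This holds by compactness, because a non-zero holomorphic form vanishes only on a null set.
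\end{proof}

\subsection{The differential inequality}

For $t\in U^\star$, put
$$\lambda_t(\alpha,e):=\ell_t(\alpha)+\sum_j|e_j|^{1/j},\qquad m(t):=\min\{\lambda_t(\alpha,e)\mid(\alpha,e)\in\K_t,\ \Pi(\alpha,e)=1\}.$$
By Lemmas \ref{par} and \ref{lin}, the minimum exists and $m$ is positive and continuous. We also write $\lambda_t(A)$ for the value on the pair attached to a class $A$. It is homogeneous of degree $1$ in $A$.

\begin{Prop}\label{super} For every $t_0\in U^\star$ close to $0$, there is a smooth function $\tilde m\geq m$ near $t_0$ with
$$\tilde m(t_0)=m(t_0)\qquad\mbox{and}\qquad\Delta\tilde m(t_0)\leq C\,m(t_0).$$
The constant $C$ is independent of $t_0$.
\end{Prop}

\begin{proof} For a real class $\alpha$ of type $(1,1)$ on $X_{t_0}$, let $\alpha(t)$ be its parallel transport along the rays from $t_0$. Put
$$\sigma=\partial_{\bar t}\alpha(t_0),\qquad\xi=\partial_t\partial_{\bar t}\alpha(t_0).$$
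These classes depend continuously on $(t_0,\alpha)$. Differentiating $a_t(\alpha(t))=0$ in $\bar t$ gives $\sigma\in F^1_{t_0}$. As $\sigma$ has no $(1,1)$-component, $\sigma\in F^2_{t_0}$. Differentiating once more and using Lemma \ref{two}(i), we see that the real class $\xi$ has type $(1,1)$. The same lemma gives
\begin{equation}\label{lap}\partial_t\partial_{\bar t}\,\ell_t(\alpha(t))\big|_{t=t_0}\leq\ell_{t_0}(\xi)+C\|\sigma\|.\end{equation}
We will find a minimiser $(\alpha,e)$ for $m(t_0)$ such that
\begin{equation}\label{gain}\ell_{t_0}(\xi)\leq-c\,\|\sigma\|^2/m(t_0).\end{equation}
This suffices. Indeed, $\tilde m(t)=\lambda_t(\alpha(t),e)$ is at least $m(t)$ by Lemma \ref{par}, and the right side of (\ref{lap}) is at most $-c\|\sigma\|^2/m+C\|\sigma\|\leq C'm$.

Consider first a point $t\in U^\star\setminus\Sigma$ and a K\"ahler model $\mu:\widetilde X\to X_t$. Let $A$ be a real $(1,1)$-class on $\widetilde X$. Attach $\sigma$ and $\xi$ to $\alpha=\mu_\star A$ at the point $t$, and omit $\mu^\star$ from the notation. Let $Y\subset\widetilde X$ be a $p$-dimensional subvariety. Extend the model and $Y$ by Lemma \ref{gen}, and transport $A$ along rays. For reasons of type, $Y\cdot A^p$ stays constant. Applying $\partial_t\partial_{\bar t}$, we get
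\begin{equation}\label{ident}Y\cdot A^{p-1}\xi=-(p-1)\,Y\cdot A^{p-2}\sigma\bar\sigma.\end{equation}
The right side is $\leq0$ when $A$ is K\"ahler.

Let $A_0$ be a K\"ahler class on $\widetilde X$ with $A_0^n=1$. List the homology classes $Y_0=\widetilde X,Y_1,Y_2,\dots$ of the irreducible subvarieties of positive dimension, and let $p_i=\dim Y_i$. For weights $w_i>0$ with sum $1$, maximise
$$f(A):=\sum_i\frac{w_i}{p_i}\,\log\frac{Y_i\cdot A^{p_i}}{Y_i\cdot A_0^{p_i}}$$
over the nef classes $A$ with $\lambda_t(A)=\lambda_t(A_0)$. This set is compact by Lemma \ref{lin}, since a nef class with $\mu_\star A=0$ vanishes by the negativity lemma. On this set, $C'A_0-A$ is nef for some $C'$, so the $i$-th term of $f$ is at most $w_i\log C'$. Hence $f$ is upper semicontinuous and has a maximiser $A$, with $f(A)\geq f(A_0)=0$. Two things follow. The class $A$ is K\"ahler by (K1), and $\liminf A^n\geq1$ as $w_0\to1$.

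The series defining $f$ converges in $C^1$ near $A$. By homogeneity, $A$ is a critical point of $f-\log\lambda_t$. Differentiate in the direction $\xi$, which leaves $e$ unchanged. By (\ref{ident}),
$$\frac{\ell_t(\xi)}{\lambda_t(A)}=\sum_iw_i\,\frac{Y_i\cdot A^{p_i-1}\xi}{Y_i\cdot A^{p_i}}\leq-w_0(n-1)\,\frac{A^{n-2}\sigma\bar\sigma}{A^n}.$$
For $w_0\geq1/2$, Lemma \ref{two}(ii) now gives $\ell_t(\xi)\leq-c\|\sigma\|^2/\lambda_t(A)$, with a uniform $c$.

Finally, approximate a minimiser for $m(t_0)$ by triples attached to such classes $A_0$ over points $t\to t_0$. Replace each $A_0$ by the corresponding $A$, with $w_0$ close enough to $1$. The new triples are bounded. Any limit lies in $\K_{t_0}$ and satisfies $\lambda_{t_0}=m(t_0)$ and $\Pi\geq1$. By homogeneity it is a minimiser, and it satisfies (\ref{gain}).
\end{proof}

\subsection{End of the proof of Theorem \ref{Main}}

We show that $U$ is dense near $0$ and that $X_0\in\Cc$. Since the origin is an arbitrary point of $\overline U$, it will follow that $\overline U$ is the whole original disc and that every fibre lies in $\Cc$.

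By Lemma \ref{lin} and Corollary \ref{limit},
\begin{equation}\label{bdd}\mbox{if $m$ is bounded along some sequence in $U^\star$ that tends to $t$, then }X_t\in\Cc.\end{equation}

{\it Step 1: $m$ is small along a sequence.} With $C$ as in Proposition \ref{super}, the function $v=\sqrt{\tilde m}$ satisfies $\Delta v\leq Cv/2-|\nabla v|^2/v$ at $t_0$. Hence, at that point,
$$\Delta\big(ve^{-C|t|^2}\big)\leq ve^{-C|t|^2}\big(C/2-4C+8C^2|t|^2\big),$$
which is negative if the disc is small. So $M:=\sqrt m\,e^{-C|t|^2}$ is a positive superharmonic function on $U^\star$.

By (\ref{bdd}) and (\ref{open}), $M$ tends to $+\infty$ at every boundary point of $U^\star$ in $\Delta$ outside the countable set $\Sigma\cup\{0\}$. Extend $M$ by $+\infty$ to $\Delta$, and add a positive superharmonic function that is infinite on this countable set. The sum is superharmonic on $\Delta$. Therefore $\Delta\setminus U^\star$ is polar, and the mean of $M$ on $\{|t|=r\}$ is $O(|\log r|)$. In particular,
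$$m(t)\leq C\,(\log|t|)^2\qquad\mbox{along a sequence }t\to0.$$

{\it Step 2: the Hodge decomposition extends across $0$.} The spaces $F^1_t$ and $F^2_t$ are the kernel and the image of holomorphic matrices. So they extend holomorphically to $0$ in their Grassmannians. By Step 1, along a sequence $t\to0$, there are K\"ahler classes $A$ on K\"ahler models of $X_t$ with $A^n=1$ and $\lambda:=\lambda_t(A)\leq C(\log|t|)^2$. By (\ref{proj}), $|\mu_\star(A^{n-2})|\leq C\lambda^{n-2}$. This bound is the reason for including $e$ in $\lambda_t$.

Let $\sigma\in F^2_t$ and $x\in\overline{F^1_t}$. For reasons of type, $x\,\bar\sigma\cdot\mu_\star(A^{n-2})=0$. So Lemma \ref{two}(ii) gives
$$c\,\lambda^{-2}|\sigma|^2\leq\big|(\sigma-x)\,\bar\sigma\cdot\mu_\star(A^{n-2})\big|\leq C\lambda^{n-2}\,|\sigma-x|\,|\sigma|.$$
Along our sequence, the angle between $F^2_t$ and $\overline{F^1_t}$ is thus at least $c\,|\log|t||^{-2n}$. If $F^2_0\cap\overline{F^1_0}$ were non-zero, this angle would be $O(|t|)$. Hence $H_\C=F^2_0\oplus\overline{F^1_0}$. After shrinking $\Delta$, the Hodge decomposition of $H_\C$ and the connection on $H^{1,1}_t$ extend smoothly to all of $\Delta$.

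{\it Step 3: $m$ is bounded.} Take $t_1\in U^\star$ and $(\alpha,e)\in\K_{t_1}$ with $\Pi(\alpha,e)=1$. Transport $\alpha$ along the segment from $t_1$ to $0$, and then along the rays from $0$. This gives a smooth map $\alpha(t)$ on $\Delta$. A polar set has length zero. So, for $t\in U^\star$, the broken segment from $t_1$ to $t$ through $0$ is a limit of broken segments contained in $U^\star$. By Lemma \ref{par}, $(\alpha(t),e)\in\K_t$ and $\Pi(\alpha(t),e)=1$. It remains to bound $z(t):=\zeta_t(\alpha(t))$.

By Taylor's formula, $z(t)=\sum z_{p,q}\,t^p\bar t^q+O(1)$, where the sum is finite and runs over $q\geq0$ and $p+q<0$. Suppose the sum is non-zero, and let $-d$ be the lowest degree $p+q$ that occurs. As $r\to0$, the function $r^dz(re^{i\phi})$ converges uniformly to a non-zero trigonometric polynomial $Q(\phi)$. Its mean is zero, because $p\neq q$ in every term. Since $U^\star$ is dense, Lemma \ref{lin} gives
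$$|Q(\phi)|\leq C\,\ell(0,Q(\phi))\qquad\mbox{for all }\phi.$$
As $\ell$ is linear, integrating over $\phi$ yields $Q=0$, a contradiction.

Thus $m$ is bounded near $0$, and $X_0\in\Cc$ by (\ref{bdd}). \hfill$\Box$

\bigskip

\noindent{\bf References.}

{\small
\rf{AB95}{L. Alessandrini, G. Bassanelli}{Modifications of Compact Balanced Manifolds}{C. R. Acad. Sci. Paris {\bf 320} (1995), 1517-1522}
\rf{Bar15}{D. Barlet}{Two Semi-continuity Results for the Algebraic Dimension of Compact Complex Manifolds}{J. Math. Sci. Univ. Tokyo {\bf 22} (2015), 39-54}
\rf{BK07}{Z. B\l{}ocki, S. Ko\l{}odziej}{On Regularization of Plurisubharmonic Functions on Manifolds}{Proc. Amer. Math. Soc. {\bf 135} (2007), 2089-2093}
\rf{Bou02}{S. Boucksom}{On the Volume of a Line Bundle}{Internat. J. Math. {\bf 13} (2002), 1043-1063}
\rf{BT87}{E. Bedford, B. A. Taylor}{Fine Topology, \v{S}ilov Boundary, and $(dd^c)^n$}{J. Funct. Anal. {\bf 72} (1987), 225-251}
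\rf{Cam91}{F. Campana}{The Class $\Cc$ is not Stable by Small Deformations}{Math. Ann. {\bf 290} (1991), 19-30}
\rf{Chi16}{I. Chiose}{The K\"ahler Rank of Compact Complex Manifolds}{J. Geom. Anal. {\bf 26} (2016), 603-615}
\rf{Dem94}{J.-P. Demailly}{Regularization of Closed Positive Currents of Type $(1,1)$ by the Flow of a Chern Connection}{Aspects Math. E26, Vieweg, 1994, 105-126}
\rf{Dem97}{J.-P. Demailly}{Complex Analytic and Differential Geometry}{online book}
\rf{DiP20}{S. Dinew, D. Popovici}{A Generalised Volume Invariant for Aeppli Cohomology Classes of Hermitian-Symplectic Metrics}{arXiv:2007.10647}
\rf{DP04}{J.-P. Demailly, M. P\u{a}un}{Numerical Characterization of the K\"ahler Cone of a Compact K\"ahler Manifold}{Ann. of Math. {\bf 159} (2004), 1247-1274}
\rf{DS18}{T.-C. Dinh, N. Sibony}{Density of Positive Closed Currents, a Theory of Non-generic Intersections}{J. Algebraic Geom. {\bf 27} (2018), 497-551}
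\rf{DX24}{T. Darvas, M. Xia}{The Volume of Pseudoeffective Line Bundles and Partial Equilibrium}{Geom. Topol. {\bf 28} (2024), 1957-1993}
\rf{Fuj78}{A. Fujiki}{Closedness of the Douady Spaces of Compact K\"ahler Spaces}{Publ. RIMS {\bf 14} (1978), 1-52}
\rf{Fuj79}{A. Fujiki}{Countability of the Douady Space of a Complex Space}{Japan. J. Math. {\bf 5} (1979), 431-447}
\rf{GL22}{V. Guedj, C. H. Lu}{Quasi-plurisubharmonic Envelopes 2: Bounds on Monge-Amp\`ere Volumes}{Algebr. Geom. {\bf 9} (2022), 688-713}
\rf{Hir62}{H. Hironaka}{An Example of a Non-K\"ahlerian Complex-analytic Deformation of K\"ahlerian Complex Structures}{Ann. of Math. {\bf 75} (1962), 190-208}
\rf{HPS18}{C. Hacon, M. Popa, C. Schnell}{Algebraic Fiber Spaces over Abelian Varieties: Around a Recent Theorem by Cao and P\u{a}un}{Contemp. Math. {\bf 712} (2018), 143-195}
\rf{Kis78}{C. O. Kiselman}{The Partial Legendre Transformation for Plurisubharmonic Functions}{Invent. Math. {\bf 49} (1978), 137-148}
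\rf{KO68}{N. Katz, T. Oda}{On the Differentiation of De Rham Cohomology Classes with Respect to Parameters}{J. Math. Kyoto Univ. {\bf 8} (1968), 199-213}
\rf{Lam99}{A. Lamari}{Courants k\"ahl\'eriens et surfaces compactes}{Ann. Inst. Fourier {\bf 49} (1999), 263-285}
\rf{Li24}{M.-L. Li}{Holomorphic Limits of K\"ahler Manifolds}{arXiv:2409.19957v4}
\rf{Li26}{M.-L. Li}{Smooth Limits of Compact K\"ahler Manifolds with Vanishing First Chern Class, I}{arXiv:2611.11925}
\rf{LP92}{C. LeBrun, Y. S. Poon}{Twistors, K\"ahler Manifolds, and Bimeromorphic Geometry. II}{J. Amer. Math. Soc. {\bf 5} (1992), 317-325}
\rf{LRWW24}{M.-L. Li, S. Rao, K. Wang, M. Wang}{Smooth Deformation Limit of Moishezon Manifolds is Moishezon}{arXiv:2407.02022v2}
\rf{LS26}{K. Liu, Y. Shen}{Families of Compact Complex Manifolds with a K\"ahler Fibre}{arXiv:2612.03350}
\rf{Pop13}{D. Popovici}{Deformation Limits of Projective Manifolds: Hodge Numbers and Strongly Gauduchon Metrics}{Invent. Math. {\bf 194} (2013), 515-534}
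\rf{Pop14}{D. Popovici}{Deformation Openness and Closedness of Various Classes of Compact Complex Manifolds; Examples}{Ann. Sc. Norm. Super. Pisa {\bf 13} (2014), 255-305}
\rf{Pop16}{D. Popovici}{Sufficient Bigness Criterion for Differences of Two Nef Classes}{Math. Ann. {\bf 364} (2016), 649-655}
\rf{Pop19}{D. Popovici}{Adiabatic Limit and Deformations of Complex Structures}{arXiv:1901.04087}
\rf{RT21}{S. Rao, I-H. Tsai}{Deformation Limit and Bimeromorphic Embedding of Moishezon Manifolds}{Commun. Contemp. Math. {\bf 23} (2021)}
\rf{Var89}{J. Varouchas}{K\"ahler Spaces and Proper Open Morphisms}{Math. Ann. {\bf 283} (1989), 13-52}
\rf{XZ26}{M. Xia, K. Zhang}{A Counterexample to the Bounded Mass Property}{arXiv:2608.21053}
\rf{Yau78}{S.-T. Yau}{On the Ricci Curvature of a Compact K\"ahler Manifold and the Complex Monge-Amp\`ere Equation. I}{Comm. Pure Appl. Math. {\bf 31} (1978), 339-411}
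}

\end{document}
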